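\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Best constants in sampling inequalities]{On the best constants in the Plancherel--P\'olya and Marcinkiewicz--Zygmund inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $h$-harmonic extensions of the samples of a trigonometric polynomial, taken along all translates of a lattice, are projections of one planar map. We use this to find the best constants in the Plancherel--P\'olya and Marcinkiewicz--Zygmund inequalities, in both directions, for all $0<p<\infty$ and all integer oversampling rates. The same method gives the best constants in Aleksandrov's $L^p$ inequalities for Clark measures.
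\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

The \emph{Paley--Wiener space} $PW^p$, $0<p<\infty$, consists of the entire functions of exponential type at most $\pi$ whose restriction to $\R$ is in $L^p$. In 1937 M.~Plancherel and G.~P\'olya~\cite{PP} proved that for $1<p<\infty$ there are constants $0<A\le B<\infty$ such that
\begin{equation}\label{eq:pp}
 A\int_\R |f(x)|^p\,dx \le \sum_{k\in\Z}|f(k)|^p \le B\int_\R |f(x)|^p\,dx
\end{equation}
for all $f\in PW^p$, and that the second inequality remains true for $0<p\le1$. In the same year J.~Marcinkiewicz and A.~Zygmund~\cite{MZ} obtained the periodic counterpart,
\begin{equation}\label{eq:mz}
 A\int_0^1 |P(e^{2\pi it})|^p\,dt \le \frac1n\sum_{k=0}^{n-1}|P(e^{2\pi ik/n})|^p \le B\int_0^1 |P(e^{2\pi it})|^p\,dt ,
\end{equation}
where $P$ is any polynomial of degree less than $n$ and the constants do not depend on $n$.

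D.~S.~Lubinsky showed in~\cite{Lub} that the two problems have the same best constants, which we call $A_p$ and $B_p$. Parseval's identity gives $A_2=B_2=1$. The large sieve method of D.~L.~Donoho and B.~F.~Logan~\cite{DL}, carried over to $L^p$ by S.~Norvidas~\cite{Nor}, gives $B_p\le 1/m_p$ for $p\ge1$, where
\[
 m_q=\frac1\pi\int_0^\pi|\cos t|^q\,dt=\frac{\Gamma((q+1)/2)}{\sqrt\pi\,\Gamma(q/2+1)},\qquad q>-1 .
\]
Apart from the case $p=2$ and the value $B_1=\pi/2$, none of the non-trivial best constants has, as far as we know, been identified. Our main result identifies all of them.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$ and $p^*=\max(p,p/(p-1))$. The best constants in~\eqref{eq:pp} and in~\eqref{eq:mz} are
\[
 A_p=\frac1{m_p}\sin^p\Bigl(\frac{\pi}{2p^*}\Bigr),\qquad
 B_p=\frac1{m_p}\cos^p\Bigl(\frac{\pi}{2p^*}\Bigr).
\]
For $0<p\le1$ they are $A_p=0$ and $B_p=1/m_p$.
\end{theorem}

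For example, $A_4=1-\frac23\sqrt2$ and $B_4=1+\frac23\sqrt2$, while $1/m_4=\frac83$. Background on these inequalities can be found in~\cite[Section~6.7]{Boas}, \cite[Section~X.7]{Zyg} and the survey~\cite{DKT}.

Both inequalities are often used with more sample points than are strictly needed, since the lower bound then survives for $p\le1$. For a positive integer $N$, consider
\begin{gather}
 A\int_\R |f(x)|^p\,dx \le \frac1N\sum_{k\in\Z}|f(k/N)|^p \le B\int_\R |f(x)|^p\,dx ,\label{eq:ppN}\\
 A\int_0^1 |P(e^{2\pi it})|^p\,dt \le \frac1{Nn}\sum_{k=0}^{Nn-1}|P(e^{2\pi ik/(Nn)})|^p \le B\int_0^1 |P(e^{2\pi it})|^p\,dt ,\label{eq:mzN}
\end{gather}
with $f$ and $P$ as above. We write
\begin{equation}\label{eq:S}
 S_q(\ph)=\frac1N\sum_{j=0}^{N-1}\Bigl|\cos\Bigl(\ph+\frac{\pi j}N\Bigr)\Bigr|^q,\qquad
 L=\frac\pi{2N},\qquad \alpha=\frac{\pi}{2\max(p,N)} .
\end{equation}

\begin{theorem}\label{thm:over}
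Let $0<p<\infty$ and let $N$ be a positive integer. The best constants $A$ and $B$ in~\eqref{eq:ppN}, and the best constants independent of $n$ in~\eqref{eq:mzN}, are the smaller and the larger of the numbers
\[
 \frac{S_p(\alpha)}{m_p},\qquad \frac{S_p(L-\alpha)}{m_p} .
\]
\end{theorem}

Theorem~\ref{thm:main} is the case $N=1$. For $N=2$ and $p=1$ the constants are $\pi/4$ and $\pi\sqrt2/4$.

Theorem~\ref{thm:main} strengthens the sharp estimate for the Riesz--Titchmarsh transform $\mathcal{R}a_j=\pi^{-1}\sum_k a_k/(j-k+\frac12)$. Indeed, let $(a_k)$ be finitely supported and put $f(x)=\pi^{-1}\sin(\pi x)\sum_k a_k/(x-k)$. The upper bound for $f(\cdot+\frac12)$ and the lower bound for $f$ give
\[
 \|\mathcal{R}a\|_p\le B_p^{1/p}\|f\|_p\le (B_p/A_p)^{1/p}\|a\|_p=\cot\Bigl(\frac\pi{2p^*}\Bigr)\|a\|_p .
\]
The inequality between the outer terms was a conjecture for about a century. R.~Ba\~nuelos and M.~Kwa\'snicki proved its analogue for the kernel $1/(\pi k)$ in~\cite{BK}, and the case of even $p$ in~\cite{BK2}. The general case was settled recently by Z.~Long~\cite{Long}.

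Our proof is built on the main idea of~\cite{BK}. There a sequence indexed by a lattice is extended to the upper half-plane as an $h$-harmonic function, where $h$ is the sum of the Poisson kernels with poles at the lattice points. We apply this construction to the samples of one function along all translates of the lattice at once. The extensions turn out to be the projections $\re(e^{-i\theta}w)$ of a single map $w$. Moreover, the weighted square gradient $h|\nabla u|^2$, which governs the quadratic variation of the corresponding martingale, is the same for all translates: it is the Jacobian of $w$. An application of Stokes' theorem then leads to the following representation.

Let $\CT_n$ be the space of functions
\begin{equation}\label{eq:Tn}
 f(z)=e^{-i(n-1)z/n}P(e^{2iz/n}),\qquad \deg P<n .
\end{equation}
We call $f\in\CT_n$ \emph{regular} if it is real on $\R$, not identically zero, and all its zeros are simple.

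\begin{theorem}\label{thm:rep}
Let $f\in\CT_n$ be regular and $0<p<\infty$. There is a finite positive measure $\nu$ on $\R/\pi\Z$ such that
\begin{equation}\label{eq:rep}
 \sum_{k=0}^{n-1}|f(\theta+\pi k)|^p=\int|\cos(\ph-\theta)|^p\,\nu(d\ph)\qquad\text{for all }\theta\in\R ,
\end{equation}
and such that
\begin{equation}\label{eq:sub}
 \int\kappa\,d\nu\ge0
\end{equation}
for every continuous $\pi$-periodic $\kappa$ with $\kappa''+p^2\kappa\ge0$ in the sense of distributions.
\end{theorem}

The condition on $\kappa$ says that $r^p\kappa(\ph)$ is subharmonic away from the origin. Thus~\eqref{eq:sub} lets us use the method of subharmonic minorants of S.~Pichorides~\cite{Pic}. For $N=1$ the numbers $\sin(\pi/(2p^*))$ and $\cos(\pi/(2p^*))$ arise exactly as in the work of I.~E.~Verbitsky~\cite{Ver} and M.~Ess\'en~\cite{Ess} on the real part of an $H^p$ function.

The closest earlier results concern matrices. Formula~\eqref{eq:rep} is modelled on the tracial joint spectral measure of O.~Hein\"avaara~\cite{Hei}. For nilpotent matrices and $p>1$, a counterpart of~\eqref{eq:sub} is the basis of Long's theorem. Long also finds the norm of any finite family of shifted discrete Hilbert transforms, and the value of $A_p$ can be extracted from that result by means of Riemann sums and~\cite{Ver,Ess}. Such norms do not give $B_p$, which requires a \emph{lower} bound for the average over all shifts. For $p>1$ we expect that the matrix results, combined with the Volterra operator model of I.~Gohberg and M.~Krein~\cite[Section~III.10]{GK}, offer a second route to Theorem~\ref{thm:over}. Our proof uses none of these results, and it covers $p\le1$.

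The identity for the Jacobian also holds for unequal spacing and unequal weights. Let $\Theta$ be a non-constant inner function in the unit disc and $K_\Theta=H^2\ominus\Theta H^2$. For $|\beta|=1$, the \emph{Clark measure} $\sigma_\beta$ is the measure on the circle whose Poisson integral is $\re((\beta+\Theta)/(\beta-\Theta))$. When $\Theta(\xi)=\xi^n$, the space $K_\Theta$ consists of the polynomials of degree less than $n$, and $\sigma_1$ is the uniform measure on the $n$-th roots of unity. A.~B.~Aleksandrov~\cite{Ale} proved that for each $p>1$ one half of~\eqref{eq:mz} holds for every $\Theta$. We obtain his result with the best constant. Below, $\|F\|_p$ refers to normalised arc length, and both sides may be infinite.

\begin{theorem}\label{thm:clark}
For every $F\in K_\Theta$ and $2\le p<\infty$,
\begin{equation}\label{eq:clark}
 \int|F|^p\,d\sigma_1\le\frac1{m_{p-2}}\,\|F\|_p^p .
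\end{equation}
For $1<p\le2$ the reverse inequality holds. In both cases $1/m_{p-2}$ is the best constant independent of $\Theta$.
\end{theorem}

Section~\ref{sec:core} contains the main line of the argument. Theorem~\ref{thm:rep} is proved in Sections~\ref{sec:h}--\ref{sec:nu}, Theorems~\ref{thm:main} and~\ref{thm:over} in Section~\ref{sec:const}, and Theorem~\ref{thm:clark} in Section~\ref{sec:clark}. The calculations and limiting procedures are collected in Section~\ref{sec:tech}.

\section{Samples as projections of a planar map}\label{sec:core}

Throughout, $z=x+iy$. We use the classical expansions
\begin{equation}\label{eq:cot}
 \re(i\cot z)=\sum_{k\in\Z}\frac{y}{|z-\pi k|^2},\qquad
 \re\frac{i}{\sin z}=\sum_{k\in\Z}\frac{(-1)^k\,y}{|z-\pi k|^2},\qquad y>0 .
\end{equation}

\subsection{The $h$-harmonic extension and its $L^p$ identity}\label{sec:h}

Let $\sigma\ne0$ be a positive, locally finite, $T$-periodic measure on $\R$. Let $g$ be a real, locally $\sigma$-integrable function with $g(t+T)=-g(t)$. With $\CP(z,t)=y/|z-t|^2$, put
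\begin{equation}\label{eq:hu}
 h(z)=\int_\R\CP(z,t)\,\sigma(dt),\qquad u(z)=\frac1{h(z)}\int_\R\CP(z,t)g(t)\,\sigma(dt) .
\end{equation}
As in~\cite{BK}, where $\sigma$ is the counting measure of a lattice, we call $u$ the \emph{$h$-harmonic extension} of $g$. For $p>1$ we have
\begin{equation}\label{eq:ito}
 \pi\int_{[0,T)}|g|^p\,d\sigma=p(p-1)\int_0^\infty\!\!\int_0^T y\,|u|^{p-2}\,h|\nabla u|^2\,dx\,dy ,
\end{equation}
with the convention $\infty\cdot0=0$. This is the analytic form of It\^o's formula for the Doob $h$-process started at infinity, and a version of the conditional Hardy--Stein identity (see~\cite{BDL}). A direct proof is given in Lemma~\ref{lem:ito}.

The factor $h|\nabla u|^2$ is a Jacobian. To see this, let $G$ and $E$ be holomorphic with $h=\re E>0$, and define real functions $u$ and $v$ by
\begin{equation}\label{eq:GE}
 G=uE+iv .
\end{equation}
Applying $\partial_x+i\partial_y$ to both sides gives $v_x+iv_y=iE\,(u_x+iu_y)$. We multiply by $u_x-iu_y$ and take imaginary parts. Together with the real part of~\eqref{eq:GE}, this yields
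\begin{equation}\label{eq:jac}
 hu=\re G,\qquad u_xv_y-u_yv_x=h|\nabla u|^2 .
\end{equation}

\subsection{All translates of the lattice at once}\label{sec:w}

Fix a regular $f\in\CT_n$. It satisfies
\[
 f(z+\pi n)=(-1)^{n-1}f(z),\qquad f(z)=O(e^{(1-1/n)|y|}).
\]
For $y>0$ the numbers $\cos z$ and $\sin z$ are linearly independent over $\R$, by~\eqref{eq:cot}. Hence there is a unique $w(z)\in\C$ such that
\begin{equation}\label{eq:w}
 f(z)=\re w(z)\,\cos z+\im w(z)\,\sin z=\tfrac12\bigl(w(z)e^{-iz}+\overline{w(z)}e^{iz}\bigr) .
\end{equation}
The map $w$ is smooth and $w(z+\pi n)=-w(z)$. We denote its Jacobian by $J$, and we let $D=[0,\pi n)\times(0,\infty)$.

For $\theta\in\R$ write $e^{-i\theta}w=u_\theta+iv_\theta$. Then $f=u_\theta\cos(z-\theta)+v_\theta\sin(z-\theta)$. In other words, $u_\theta$ and $v_\theta$ satisfy~\eqref{eq:GE} with
\[
 G(z)=\frac{if(z)}{\sin(z-\theta)},\qquad E(z)=i\cot(z-\theta) .
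\]
By~\eqref{eq:cot}, $h_\theta=\re E$ is the function $h$ of~\eqref{eq:hu} for the counting measure of $\theta+\pi\Z$. We also have
\[
 \frac{f(z)}{\sin(z-\theta)}=\sum_{k=0}^{n-1}\frac{(-1)^kf(\theta+\pi k)}{n\sin((z-\theta-\pi k)/n)} .
\]
This follows from Liouville's theorem, as both sides change sign under $z\mapsto z+\pi n$, have the same poles and residues, and tend to zero as $|y|\to\infty$. By~\eqref{eq:cot} and the first part of~\eqref{eq:jac}, $u_\theta$ is therefore the $h_\theta$-harmonic extension of
\[
 g(\theta+\pi k)=(-1)^kf(\theta+\pi k),\qquad k\in\Z ,
\]
and $g(t+\pi n)=-g(t)$.

A rotation does not change the Jacobian. Thus the second part of~\eqref{eq:jac} gives
\[
 h_\theta|\nabla u_\theta|^2=J\qquad\text{for every }\theta ,
\]
and in particular $J\ge0$. Formula~\eqref{eq:ito} with $T=\pi n$ becomes
\begin{equation}\label{eq:samples}
 \pi\sum_{k=0}^{n-1}|f(\theta+\pi k)|^p=p(p-1)\int_D y\,|u_\theta|^{p-2}J\,dx\,dy,\qquad p>1 .
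\end{equation}

\subsection{The representing measure, proof of Theorem~\ref{thm:rep}}\label{sec:nu}

It remains to pass from the exponent $p-2$ in~\eqref{eq:samples} to the exponent $p$ without losing positivity. In the upper half-plane $w$ vanishes exactly where $f$ does. Away from these points we write $w=e^{s+i\ph}$, so that $f=e^s\cos(z-\ph)$, and we put
\begin{equation}\label{eq:R}
 R=\im\tan(z-\ph)=\frac{\sinh2y}{2|\cos(z-\ph)|^2}=\frac{|w|^2\sinh2y}{2|f|^2}>0 .
\end{equation}
By Lemma~\ref{lem:w}, $w$ extends smoothly to the real line and has no zeros there. Let $Z$ be the set of zeros of $f$ in $[0,\pi n)$. For $p>0$ define a positive measure $\nu$ on $\R/\pi\Z$ by
\begin{equation}\label{eq:nu}
 \int\kappa\,d\nu=\frac{p(p+1)}\pi\int_D|w|^{p-2}\kappa(\ph)\,RJ\,dx\,dy+\sum_{x\in Z}|w(x)|^p\kappa(\ph(x)) .
\end{equation}
In Lemma~\ref{lem:stokes} we prove that $\nu$ is finite and that
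\begin{equation}\label{eq:stokes}
 \pi\int\kappa\,d\nu=\int_D y\,|w|^{p-2}\bigl(\kappa''(\ph)+p^2\kappa(\ph)\bigr)J\,dx\,dy
\end{equation}
for every $\pi$-periodic $\kappa\in C^2(\R)$. This gives~\eqref{eq:sub} for $\kappa\in C^2$. The general case follows by mollification, which preserves the condition $\kappa''+p^2\kappa\ge0$.

If $p>2$, then $\kappa(\ph)=|\cos(\ph-\theta)|^p$ is of class $C^2$, and
\begin{equation}\label{eq:ode}
 \kappa''(\ph)+p^2\kappa(\ph)=p(p-1)|\cos(\ph-\theta)|^{p-2} .
\end{equation}
Since $|w|\cos(\ph-\theta)=u_\theta$, formulas~\eqref{eq:samples} and~\eqref{eq:stokes} prove~\eqref{eq:rep} for $p>2$. Written out, \eqref{eq:rep} says that
\[
 \sum_{k=0}^{n-1}|f(\theta+\pi k)|^p=\frac{p(p+1)}\pi\int_D|u_\theta|^p\,\frac{RJ}{|w|^2}\,dx\,dy+\sum_{x\in Z}|u_\theta(x)|^p .
\]
Here $|u_\theta|\le|w|$, the function $w$ is bounded by Lemma~\ref{lem:w}, and $|w|^{q-2}RJ$ is integrable for every $q>0$ by Lemma~\ref{lem:stokes}. Hence both sides, with $0^p=0$, are holomorphic functions of $p$ in the half-plane $\re p>0$. They agree for $p>2$, and so for all $p>0$. Theorem~\ref{thm:rep} is proved.

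\subsection{The best constants, proof of Theorems~\ref{thm:main} and~\ref{thm:over}}\label{sec:const}

Let $f\in\CT_n$ be regular, with $P$ as in~\eqref{eq:Tn}, and let $\|\nu\|$ be the mass of $\nu$. We average~\eqref{eq:rep} over $\theta=\pi j/N$, $0\le j<N$, and separately over $\theta\in[0,\pi)$. The results are
\[
 \frac1N\sum_{k=0}^{Nn-1}|P(e^{2\pi ik/(Nn)})|^p=\int S_p\,d\nu,\qquad
 n\int_0^1|P(e^{2\pi it})|^p\,dt=m_p\|\nu\| .
\]
To obtain~\eqref{eq:mzN} for this $P$, we must show that
\begin{equation}\label{eq:between}
 \frac1{\|\nu\|}\int S_p\,d\nu\quad\text{lies between } S_p(\alpha)\text{ and } S_p(L-\alpha) .
\end{equation}
For every real $q$ the function $S_q$ is even, $2L$-periodic and smooth on $(0,L)$. By Lemma~\ref{lem:mono} it is monotone on $(0,L)$. If $p\le N$, then $\alpha=L$, and~\eqref{eq:between} follows from the positivity of $\nu$.

Suppose that $p>N$, so that $p>1$ and $\alpha=\pi/(2p)<L$. Then $S_p\in C^1(\R)$, and by~\eqref{eq:ode},
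\[
 S_p''+p^2S_p=p(p-1)S_{p-2}\qquad\text{on }(0,L).
\]
In particular, $S_p''=O(1+d^{p-2})$, where $d$ is the distance to $\{0,L\}$. Choose $c\in\{-1,1\}$ so that $cS_{p-2}$ is non-decreasing on $(0,L)$. Both $cS_p(\ph)$ and $-cS_p(L-\ph)$ then satisfy the assumptions of Lemma~\ref{lem:minorant}. That lemma provides functions $\kappa_1$ and $\kappa_2$, admissible in~\eqref{eq:sub}, such that
\[
 \kappa_1(\ph)\le c\bigl(S_p(\ph)-S_p(\alpha)\bigr),\qquad
 \kappa_2(L-\ph)\le c\bigl(S_p(L-\alpha)-S_p(\ph)\bigr) .
\]
The function $\kappa_2(L-\ph)$ is admissible too. Integrating with respect to $\nu$, we get~\eqref{eq:between}.

We now remove the assumption that $f$ is regular. The space $\CT_n$ is invariant under $f\mapsto f^\#$, where $f^\#(z)=\overline{f(\bar z)}$. Therefore it is the complexification of the real space of those $f\in\CT_n$ which are real on $\R$. The product of the discriminant of $P$ and its coefficient of degree $n-1$ is a non-zero polynomial on $\CT_n$, so it is non-zero on a dense subset of this real space. Thus regular functions are dense there, and~\eqref{eq:mzN} holds whenever $f$ is real on $\R$. For a general $f$ we apply this to $f_t=\frac12(e^{it}f+e^{-it}f^\#)$ and average over $t$, using
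\begin{equation}\label{eq:average}
 \frac1\pi\int_0^\pi\bigl|\tfrac12(e^{it}a+e^{-it}b)\bigr|^p\,dt=m_p|a|^p\qquad\text{if }|a|=|b| .
\end{equation}

This proves~\eqref{eq:mzN} with the stated constants. By Lemma~\ref{lem:transfer}, any constants that work in~\eqref{eq:mzN} for all $n$ also work in~\eqref{eq:ppN}. By Lemma~\ref{lem:sharp}, the stated constants cannot be improved in~\eqref{eq:ppN}. Hence they are optimal in both inequalities. This proves Theorem~\ref{thm:over}, and with it Theorem~\ref{thm:main}.

\subsection{On Clark measures, proof of Theorem~\ref{thm:clark}}\label{sec:clark}

We need two known facts, for which we refer to~\cite[Chapters~9--11]{CMR}.

First, by theorems of D.~Clark and A.~Poltoratski, $\Theta$ has non-tangential limit $\beta$ at $\sigma_\beta$-almost every point, and every $F\in K_\Theta$ has non-tangential limits $\sigma_\beta$-almost everywhere. The resulting map $K_\Theta\to L^2(\sigma_\beta)$ is unitary, and
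\begin{equation}\label{eq:cauchy}
 \frac{F(\lambda)}{1-\bar\beta\Theta(\lambda)}=\int\frac{F(\xi)}{1-\bar\xi\lambda}\,\sigma_\beta(d\xi),\qquad|\lambda|<1 .
\end{equation}
Second, by Aleksandrov's disintegration theorem, the average of $\sigma_\beta$ over $|\beta|=1$ is normalised arc length.

The formula $F^\#(\xi)=\Theta(\xi)\overline{\xi F(\xi)}$ on the circle defines an anti-unitary involution of $K_\Theta$. It sends the reproducing kernel $(1-\overline{\Theta(\lambda)}\Theta(\xi))/(1-\bar\lambda\xi)$ to $(\Theta(\xi)-\Theta(\lambda))/(\xi-\lambda)$. Hence $F^\#=\beta\,\overline{\xi F}$ holds $\sigma_\beta$-almost everywhere when $F$ is such a kernel, and by density for all $F\in K_\Theta$. In view of~\eqref{eq:average}, we may assume that $F=F^\#\ne0$.

Since $|\Theta|<1$ in the disc, the equation
\[
 2e^{iz}F(e^{2iz})=w(z)+\Theta(e^{2iz})\overline{w(z)}
\]
defines a smooth map $w$ on the upper half-plane, with isolated zeros. Let $J$ be its Jacobian, and write $e^{-i\theta}w=u_\theta+iv_\theta$ and $\beta=e^{2i\theta}$. Then $u_\theta$ and $v_\theta$ satisfy~\eqref{eq:GE} with
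\[
 G(z)=\frac{2e^{i(z-\theta)}F(e^{2iz})}{1-\bar\beta\Theta(e^{2iz})},\qquad
 E(z)=\frac{\beta+\Theta(e^{2iz})}{\beta-\Theta(e^{2iz})} .
\]
Let $\sigma$ be the $\pi$-periodic measure that corresponds to $\sigma_\beta$ under $\xi=e^{2it}$. The function $g(t)=e^{i(t-\theta)}F(e^{2it})$ satisfies $g(t+\pi)=-g(t)$, and it is real $\sigma$-almost everywhere because $F=F^\#$. The definition of $\sigma_\beta$ and~\eqref{eq:cauchy} read
\[
 \re E(z)=\int_{[0,\pi)}\re(i\cot(z-t))\,\sigma(dt),\qquad
 G(z)=\int_{[0,\pi)}\frac{i\,g(t)}{\sin(z-t)}\,\sigma(dt) .
\]
By~\eqref{eq:cot} and~\eqref{eq:jac}, $u_\theta$ is the $h$-harmonic extension of $g$, and $h|\nabla u_\theta|^2=J$. Thus~\eqref{eq:ito} gives
\[
 \pi\int|F|^p\,d\sigma_\beta=p(p-1)\int_0^\infty\!\!\int_0^\pi y\,|u_\theta|^{p-2}J\,dx\,dy .
\]
Averaging over $\theta\in[0,\pi)$, we find that
\[
 \pi\|F\|_p^p=m_{p-2}\,p(p-1)\int_0^\infty\!\!\int_0^\pi y\,|w|^{p-2}J\,dx\,dy .
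\]
Since $|u_0|\le|w|$, we obtain~\eqref{eq:clark} for $p\ge2$, and its reverse for $1<p\le2$.

For sharpness, take $\Theta(\xi)=(\xi-r)/(1-r\xi)$ and $F(\xi)=1/(1-r\xi)$, with $0<r<1$. Then $\sigma_1=\frac{1-r}{1+r}\delta_1$. As $r\to1$,
\[
 (1-r)^{p-1}\!\int|F|^p\,d\sigma_1\to\frac12,\qquad
 (1-r)^{p-1}\|F\|_p^p\to\frac1{2\pi}\int_\R\frac{dt}{(1+t^2)^{p/2}}=\frac{m_{p-2}}2 .
\]
This completes the proof of Theorem~\ref{thm:clark}.

\section{Technical results}\label{sec:tech}

We first prove the identity stated in Section~\ref{sec:h}.

\begin{lemma}\label{lem:ito}
For $h$ and $u$ as in~\eqref{eq:hu} and $p>1$, formula~\eqref{eq:ito} holds as an equality in $[0,\infty]$.
\end{lemma}

\begin{proof}
Let $\Phi\in C^2(\R)$ be even and convex, with $\Phi(0)=0$ and $\Phi'$ bounded. Since $h$ and $hu$ are harmonic, $\Delta(h\Phi(u))=\Phi''(u)h|\nabla u|^2$. The function $h\Phi(u)$ is $T$-periodic. Hence $I(y)=\int_0^Th\Phi(u)\,dx$ satisfies
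\[
 I''(y)=\int_0^T\Phi''(u)\,h|\nabla u|^2\,dx\ge0 .
\]
By the second formula in~\eqref{eq:cot}, rescaled, $hu\to0$ uniformly as $y\to\infty$. As $0\le h\Phi(u)\le\|\Phi'\|_\infty|hu|$, the convex function $I$ tends to zero at infinity. It follows that $I(\eps)=\int_\eps^\infty(y-\eps)I''(y)\,dy$, and so $I(0+)=\int_0^\infty yI''(y)\,dy$.

To evaluate $I(0+)$, put
\[
 \delta_y(g)=\int_0^T\!\!\int_\R\CP(z,t)\,|u(z)-g(t)|\,\sigma(dt)\,dx .
\]
For integrands invariant under $(x,t)\mapsto(x+T,t+T)$, we may integrate over $x\in\R$, $t\in[0,T)$ instead. Since $\int_\R\CP(z,t)\,dx=\pi$, we get
\[
 \Bigl|I(y)-\pi\int_{[0,T)}\Phi(g)\,d\sigma\Bigr|\le\|\Phi'\|_\infty\,\delta_y(g),\qquad
 \delta_y(g)\le2\pi\int_{[0,T)}|g|\,d\sigma .
\]
If $g$ is continuous, then $h(z)|u(z)-g(x)|\le\int\CP(z,t)|g(t)-g(x)|\,\sigma(dt)$. In this case
\[
 \delta_y(g)\le2\int_{[0,T)}\int_\R\CP(z,t)\,|g(x)-g(t)|\,dx\,\sigma(dt)\to0\qquad\text{as }y\to0 .
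\]
Each $\delta_y$ is a seminorm, so by density $\delta_y(g)\to0$ for all $g$. We conclude that
\[
 \pi\int_{[0,T)}\Phi(g)\,d\sigma=\int_0^\infty\!\!\int_0^Ty\,\Phi''(u)\,h|\nabla u|^2\,dx\,dy .
\]
Now let $\Phi''$ run through non-negative, even, continuous, compactly supported functions that increase to $p(p-1)|\cdot|^{p-2}$, and use monotone convergence.
\end{proof}

The next three lemmas establish~\eqref{eq:stokes}. In them $f\in\CT_n$ is regular, $p>0$, the function $\kappa\in C^2(\R)$ is $\pi$-periodic, and the notation is that of Sections~\ref{sec:w} and~\ref{sec:nu}.

\begin{lemma}\label{lem:w}
\textup{(a)} The map $w$ extends smoothly to $\C$. On the real line, $w=e^{ix}(f+if')\ne0$ and $\im(\bar w\,w_x)=f\,(f+f'')$.

\textup{(b)} For $y>0$ we have $|f|/\cosh y\le|w|\le|f|/\sinh y$ and $R\le\coth y$.

\textup{(c)} As $y\to\infty$, uniformly in $x$, we have $w=O(e^{-y/n})$, $f'/f=O(1)$ and $|\nabla w|=O(|w|)$.
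\end{lemma}

\begin{proof}
Solving~\eqref{eq:w} together with its complex conjugate, we find that
\begin{equation}\label{eq:wexplicit}
 w(z)=e^{ix}\,\frac{e^yf(x+iy)-e^{-y}f(x-iy)}{\sinh2y} .
\end{equation}
The numerator is real-analytic and vanishes for $y=0$. This gives the extension and its boundary values. These are non-zero because the zeros of $f$ are simple. On the real line $w_x=ie^{ix}(f+f'')$, and (a) follows.

Part (b) follows from $f=|w|\cos(z-\ph)$, formula~\eqref{eq:R}, and the inequalities $\sinh y\le|\cos(z-\ph)|\le\cosh y$.

The first bound in (c) follows from (b). The second holds because $\xi P'(\xi)/P(\xi)$ is bounded near $\xi=0$. Finally, \eqref{eq:wexplicit} gives $|\nabla w|\le Ce^{-y}(|f|+|f'|)$ for $y\ge1$. This is $O(|w|)$ by the second bound and (b).
\end{proof}

\begin{lemma}\label{lem:form}
On the set $\{y>0,\ f\ne0\}$ let $\eta=\im(df/f)$ and
\[
 \omega=e^{ps}\bigl(p(y-R)\kappa(\ph)\,d\ph-y\kappa'(\ph)\,ds-\kappa(\ph)\,\eta\bigr) .
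\]
Then $\omega$ is a well-defined $C^1$ form, invariant under $z\mapsto z+\pi n$, and
\[
 d\omega=|w|^{p-2}\bigl(y(\kappa''+p^2\kappa)-p(p+1)R\kappa\bigr)J\,dx\wedge dy .
\]
\end{lemma}

\begin{proof}
The first two claims hold because $\kappa$ is $\pi$-periodic and the shift changes $w$ and $f$ at most by a sign.

Let $\tau=\tan(z-\ph)$, so that $R=\im\tau$. Logarithmic differentiation of $f=e^s\cos(z-\ph)$ gives $df/f=ds+\tau\,d\ph-\tau\,dz$. Since $df\wedge dz=0$, we have
\[
 \eta=R\,d\ph-\im(\tau\,dz),\qquad \Omega:=(ds+\tau\,d\ph)\wedge dz=0 .
\]
Furthermore, $d\tau=(1+\tau^2)(dz-d\ph)$, and so $d(z-\tau)\wedge d\ph=\tau^2\,d\ph\wedge dz$. Consequently,
\begin{align*}
 ds\wedge dy-d\ph\wedge\eta&=\im\Omega=0,\\
 d(y-R)\wedge d\ph-ds\wedge\eta&=\im(\tau\Omega)-R\,ds\wedge d\ph=-R\,ds\wedge d\ph .
\end{align*}
On the other hand, $\eta$ is closed, and the product rule gives
\begin{align*}
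 e^{-ps}d\omega&=\bigl(y(\kappa''+p^2\kappa)-p^2R\kappa\bigr)\,ds\wedge d\ph+\kappa'\,\bigl(ds\wedge dy-d\ph\wedge\eta\bigr)\\
 &\qquad+p\kappa\,\bigl(d(y-R)\wedge d\ph-ds\wedge\eta\bigr) .
\end{align*}
It remains to insert the two identities above and $ds\wedge d\ph=|w|^{-2}J\,dx\wedge dy$.
\end{proof}

\begin{lemma}\label{lem:stokes}
The functions $y|w|^{p-2}J$ and $R|w|^{p-2}J$ are integrable over $D$, and~\eqref{eq:stokes} holds.
\end{lemma}

\begin{proof}
We regard $D$ as a half-cylinder. The function $f$ has finitely many zeros in its closure. By Lemma~\ref{lem:w}, both functions are $O(ye^{-py/n})$ as $y\to\infty$. Near a non-real zero $z_0$ of $f$, $|w|$ is comparable to $|z-z_0|$, so both are $O(|z-z_0|^{p-2})$. Near a real zero $x_0$, $w$ does not vanish, and $R=O(|z-x_0|^{-1})$ by~\eqref{eq:R}. Elsewhere both functions are locally bounded up to the real line. This proves integrability.

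Apply Stokes' theorem to $\omega$ on the part of $D$ where $\eps<y<Y$, with discs of radius $\rho$ about the non-real zeros removed. On the boundaries of these discs $ds$, $d\ph$ and $\eta$ are $O(1/\rho)$, and $e^{ps}=O(\rho^p)$. Their contribution is therefore $O(\rho^p)$. The line $y=Y$ contributes $O(Ye^{-pY/n})$, by Lemma~\ref{lem:w}. Hence $\int_Dd\omega$ is the limit, as $\eps\to0$, of
\begin{equation}\label{eq:boundary}
 \int_0^{\pi n}|w|^p\Bigl(y(p\kappa\ph_x-\kappa's_x)-p\kappa R\ph_x-\kappa\im\frac{f'}f\Bigr)\Big|_{y=\eps}\,dx .
\end{equation}

The derivatives of $s$ and $\ph$ are bounded near the real line, so the first term in~\eqref{eq:boundary} is $O(\eps)$.

For the second term, \eqref{eq:R} gives
\[
 R\ph_x=\frac{\sinh2y}{2|f|^2}\,\im(\bar w\,w_x) .
\]
This tends to zero as $y\to0$ whenever $f(x)\ne0$. Near a real zero $x_0$, $|f|$ is comparable to $|z-x_0|$, and $\im(\bar w\,w_x)=O(|z-x_0|)$ by Lemma~\ref{lem:w}(a). Thus $R\ph_x$ is bounded near the real line, and the second term tends to zero by dominated convergence.

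Finally, $-\im(f'/f)$ is $O(y)$ away from the real zeros, and it equals $\CP(z,x_0)+O(y)$ near a real zero $x_0$. Therefore
\[
 \int_Dd\omega=\pi\sum_{x\in Z}|w(x)|^p\kappa(\ph(x)) .
\]
By Lemma~\ref{lem:form} and~\eqref{eq:nu}, this is~\eqref{eq:stokes}.
\end{proof}

The following two lemmas concern the functions $S_q$ of~\eqref{eq:S}. Their extrema were studied by K.~B.~Stolarsky~\cite{Sto} and by N.~Nikolov and R.~Rafailov~\cite{NR}. The idea of counting zeros with respect to the exponent is taken from~\cite{NR}.

\begin{lemma}\label{lem:mono}
For every real $q$, the function $S_q$ is monotone, possibly constant, on $(0,L)$.
\end{lemma}

\begin{proof}
For $q=0,2,\ldots,2N-2$, $S_q$ is a trigonometric polynomial of degree less than $2N$ with period $\pi/N$, so it is constant.

Fix $\ph\in(0,L)$ and put $\ph_j=\ph+\pi j/N$. No $\ph_j$ is a multiple of $\pi/2$, and the numbers $|\cos\ph_j|$, $0\le j<N$, are distinct. We have
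\[
 S_q'(\ph)=-\frac qN\sum_{j=0}^{N-1}\tan\ph_j\,|\cos\ph_j|^q .
\]
As a function of $q$, the sum is a combination of $N$ distinct real exponentials with non-zero coefficients. By Rolle's theorem it has at most $N-1$ real zeros, and these must be $2,4,\ldots,2N-2$. So for any $q\notin\{0,2,\ldots,2N-2\}$, the derivative $S_q'$ has no zeros in $(0,L)$.
\end{proof}

\begin{lemma}\label{lem:minorant}
Suppose that $\alpha=\pi/(2p)<L$. Let $g\in C^1(\R)$ be even, $2L$-periodic and smooth on $(0,L)$. Assume that $g''+p^2g$ is non-decreasing on $(0,L)$ and that $\ph g''(\ph)\to0$ as $\ph\to0+$. Then there is a $2L$-periodic $\kappa\in C^1(\R)$ such that $\kappa\le g-g(\alpha)$ and $\kappa''+p^2\kappa\ge0$ in the sense of distributions.
\end{lemma}

\begin{proof}
By symmetry, $g'(0)=g'(L)=0$. The function $W=g''\sin p\ph-pg'\cos p\ph$ satisfies $W(0+)=0$ and $W'=(g''+p^2g)'\sin p\ph\ge0$ on $(0,\alpha]$. Hence $W\ge0$ there. In particular $g''(\alpha)=W(\alpha)\ge0$, and $g'/\sin p\ph$ is non-decreasing on $(0,\alpha]$. Thus $g'(\ph)\le g'(\alpha)\sin p\ph$, and integration over $[\ph,\alpha]$ gives
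\[
 g(\ph)-g(\alpha)\ge-p^{-1}g'(\alpha)\cos p\ph,\qquad0\le\ph\le\alpha .
\]

Let $\kappa$ be the right-hand side on $[0,\alpha]$ and $g-g(\alpha)$ on $[\alpha,L]$, and extend it to an even $2L$-periodic function. Then $\kappa\le g-g(\alpha)$. The values and derivatives match at $\alpha$, and $\kappa'(0)=\kappa'(L)=0$, so $\kappa\in C^1(\R)$. On $(0,\alpha)$ we have $\kappa''+p^2\kappa=0$, and on $(\alpha,L)$,
\[
 \kappa''+p^2\kappa=g''+p^2g-p^2g(\alpha)\ge g''(\alpha)\ge0 .
\]
The continuous function $\kappa'(\ph)+p^2\int_0^\ph\kappa$ thus has a non-negative derivative outside a discrete set. So it is non-decreasing, which is the last assertion.
\end{proof}

The last two lemmas connect the periodic problem with the problem on the line. For $N=1$ the first one is due to Lubinsky~\cite{Lub}. By the \emph{spectrum} of a function we mean the support of its Fourier transform, normalised so that $e^{i\lambda x}$ has spectrum $\{\lambda\}$. We fix a Schwartz function $\chi$ with $\chi(0)=1$ and spectrum in $[-1,1]$.

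\begin{lemma}\label{lem:transfer}
If~\eqref{eq:mzN} holds for all $n$ and $P$, then~\eqref{eq:ppN} holds with the same constants.
\end{lemma}

\begin{proof}
A function $f\in PW^p$ is bounded on $\R$ together with each of its derivatives, and it has spectrum in $[-\pi,\pi]$; see~\cite{Boas}. The Schwartz functions $f((1-\eps)x)\chi(\eps x)$ have spectrum in $(-\pi,\pi)$ and converge to $f$ in $L^p$. By the classical upper bound in~\eqref{eq:pp}, applied to translates, the sums in~\eqref{eq:ppN} converge as well. So we may assume that $f$ is a Schwartz function with spectrum in $(-\pi,\pi)$.

For odd $n$ let $f_n(x)=\sum_{l\in\Z}f(x+ln)$. By Poisson's summation formula, $f_n$ is a combination of the functions $e^{2\pi ijx/n}$ with $|j|\le(n-1)/2$. Thus $|f_n(x)|=|P(e^{2\pi ix/n})|$ with $\deg P<n$, and~\eqref{eq:mzN} gives
\[
 A\int_{-n/2}^{n/2}|f_n|^p\,dx\le\frac1N\sum_{-n/2\le k/N<n/2}|f_n(k/N)|^p\le B\int_{-n/2}^{n/2}|f_n|^p\,dx .
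\]
On $[-n/2,n/2]$ we have $f_n-f=O(n^{-M})$ for every $M$, so we can let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:sharp}
If~\eqref{eq:ppN} holds for all $f\in PW^p$, then $S_p(\alpha)$ and $S_p(L-\alpha)$ belong to $[Am_p,Bm_p]$.
\end{lemma}

\begin{proof}
We claim that every $F$ in the Hardy space $H^p$ of the upper half-plane satisfies
\begin{equation}\label{eq:hardy}
 Am_p\int_\R|F|^p\,dx\le\int_\R|F|^pS_p(\arg F)\,dx\le Bm_p\int_\R|F|^p\,dx .
\end{equation}
The middle term is the average of the numbers $\|\re(e^{i\pi j/N}F)\|_p^p$, so all three terms are continuous on $L^p$. Schwartz functions with compact spectrum in $[0,\infty)$ are dense in $H^p$: replace $F$ by $F(\cdot+i\delta)$, multiply by $e^{i\eps x}\chi(\eps x)$, and cut off the Fourier transform smoothly. It is therefore enough to consider such $F$.

For small $\eps>0$, the function $f_\eps(x)=\re(e^{-i\pi x}F(\eps x))$ has spectrum in $[-\pi,\pi]$, and so it belongs to $PW^p$. By convergence of Riemann sums,
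\[
 \eps\sum_{k\in\Z}|f_\eps(k+t)|^p=\eps\sum_{k\in\Z}\bigl|\re\bigl(e^{-i\pi t}F(\eps k+\eps t)\bigr)\bigr|^p\to\int_\R|F|^p|\cos(\arg F-\pi t)|^p\,dx ,
\]
uniformly in $t\in[0,1]$. We average over $t=j/N$, $0\le j<N$, and separately over $t\in[0,1]$. Then~\eqref{eq:ppN} for $f_\eps$ gives~\eqref{eq:hardy} in the limit.

Let $\ph_0\in\{0,L\}$. If $p\ge N$, take $F(z)=e^{i\ph_0}(1-iz)^{-\gamma}$ with $\gamma>1/p$. Then $\arg F(x)=\ph_0+\gamma\arctan x$. As $\gamma$ decreases to $1/p$, the symmetric probability measure $|F|^p\,dx/\|F\|_p^p$ escapes to $\pm\infty$. Hence the mean of $S_p(\arg F)$ with respect to this measure tends to
\[
 \tfrac12\bigl(S_p(\ph_0-\alpha)+S_p(\ph_0+\alpha)\bigr).
\]
This equals $S_p(\alpha)$ for $\ph_0=0$, and $S_p(L-\alpha)$ for $\ph_0=L$.

If $p<N$, take $F(z)=e^{i\ph_0}\prod_{j=1}^M(z-j)^{-1/N}$ with $Mp>N$. Then $F\in H^p$, because $|F(x+iy)|\le|F(x)|$ and $|F|^p$ is integrable over $\R$. Almost everywhere on $\R$ we have $\arg F\in\ph_0+2L\Z$, so that $S_p(\arg F)=S_p(\ph_0)$. Since $\alpha=L$ in this case, the two choices of $\ph_0$ give the two required values.
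\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} A.~B.~Aleksandrov, \emph{Inner functions and related spaces of pseudocontinuable functions}, Zap. Nauchn. Sem. LOMI 170 (1989), 7--33.

\bibitem{BK} R.~Ba\~nuelos, M.~Kwa\'snicki, \emph{On the $\ell^p$-norm of the discrete Hilbert transform}, Duke Math. J. 168 (2019), 471--504.

\bibitem{BK2} R.~Ba\~nuelos, M.~Kwa\'snicki, \emph{The $\ell^p$ norm of the Riesz--Titchmarsh transform for even integer $p$}, J. London Math. Soc. 109 (2024), e12888.

\bibitem{Boas} R.~P.~Boas, \emph{Entire Functions}, Academic Press, New York, 1954.

\bibitem{BDL} K.~Bogdan, B.~Dyda, T.~Luks, \emph{On Hardy spaces of local and nonlocal operators}, Hiroshima Math. J. 44 (2014), 193--215.

\bibitem{CMR} J.~A.~Cima, A.~L.~Matheson, W.~T.~Ross, \emph{The Cauchy Transform}, Amer. Math. Soc., Providence, 2006.

\bibitem{DKT} F.~Dai, E.~Kosov, V.~Temlyakov, \emph{A survey of sampling discretization of integral and uniform norms}, arXiv:2603.02459.

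\bibitem{DL} D.~L.~Donoho, B.~F.~Logan, \emph{Signal recovery and the large sieve}, SIAM J. Appl. Math. 52 (1992), 577--591.

\bibitem{Ess} M.~Ess\'en, \emph{A superharmonic proof of the M.~Riesz conjugate function theorem}, Ark. Mat. 22 (1984), 241--249.

\bibitem{GK} I.~C.~Gohberg, M.~G.~Krein, \emph{Theory and Applications of Volterra Operators in Hilbert Space}, Amer. Math. Soc., Providence, 1970.

\bibitem{Hei} O.~Hein\"avaara, \emph{Tracial joint spectral measures}, Invent. Math. 239 (2025); arXiv:2310.03227.

\bibitem{Long} Z.~Long, \emph{Sharp noncommutative Hilbert and Riesz inequalities: classification and spectral corrections}, arXiv:2610.10158.

\bibitem{Lub} D.~S.~Lubinsky, \emph{On sharp constants in Marcinkiewicz--Zygmund and Plancherel--Polya inequalities}, Proc. Amer. Math. Soc. 142 (2014), 3575--3584.

\bibitem{MZ} J.~Marcinkiewicz, A.~Zygmund, \emph{Mean values of trigonometrical polynomials}, Fund. Math. 28 (1937), 131--166.

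\bibitem{NR} N.~Nikolov, R.~Rafailov, \emph{On the sum of powered distances to certain sets of points on the circle}, Pacific J. Math. 253 (2011), 157--168.

\bibitem{Nor} S.~Norvidas, \emph{Concentration of $L^p$-bandlimited functions on discrete sets}, Lith. Math. J. 54 (2014), 471--481.

\bibitem{Pic} S.~K.~Pichorides, \emph{On the best values of the constants in the theorems of M.~Riesz, Zygmund and Kolmogorov}, Studia Math. 44 (1972), 165--179.

\bibitem{PP} M.~Plancherel, G.~P\'olya, \emph{Fonctions enti\`eres et int\'egrales de Fourier multiples, II}, Comment. Math. Helv. 10 (1937), 110--163.

\bibitem{Sto} K.~B.~Stolarsky, \emph{The sum of the distances to certain pointsets on the unit circle}, Pacific J. Math. 59 (1975), 241--251.

\bibitem{Ver} I.~E.~Verbitsky, \emph{An estimate of the norm of a function in a Hardy space in terms of the norms of its real and imaginary parts}, Mat. Issled. 54 (1980), 16--20.

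\bibitem{Zyg} A.~Zygmund, \emph{Trigonometric Series}, 2nd ed., Cambridge Univ. Press, 1959.

\end{thebibliography}

\end{document}
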